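\documentclass[reqno,11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\def\R{\mathbb R}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\cH{\mathcal H}

\title[Density of smooth solutions and generic non-existence]{Density of smooth solutions and generic non-existence for the nonlinear wave equation at super-critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the smooth solutions of the cubic wave equation on $\T^3$ are dense in the space of \emph{all} paths $C([0,T];H^s)\cap C^1([0,T];H^{s-1})$ for $0\leq s<\frac14$. The same holds on $\T^2$, where the exponent $\frac14$ is optimal, and there is an analogous statement for other powers. As a consequence, for generic data in the sense of Baire, every path issued from the data is a strong limit point of the solutions obtained by mollifying the data. These solutions therefore diverge even as distributions, although they converge almost surely in the probabilistic Cauchy theory. For powers higher than cubic and $s$ slightly below the critical exponent, we also prove that generic data admit no distributional solution in $L^\infty_tH^s$.
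\\

{\large R\'esum\'e.} Nous montrons qu'en basse r\'egularit\'e toute trajectoire est limite forte de solutions r\'eguli\`eres de l'\'equation des ondes non lin\'eaire. Pour les puissances sur-cubiques, juste en dessous de la r\'egularit\'e critique, une donn\'ee g\'en\'erique n'admet aucune solution qui garde sa r\'egularit\'e.
\end{abstract}

\maketitle
\setlength{\parskip}{0.3em}

\section{Introduction}

This article concerns the real-valued solutions of
\begin{equation}\label{nlw}
\begin{cases}
\partial_t^2u-\Delta u+|u|^{2\sigma}u=0,\qquad (t,x)\in[0,T]\times\T^d,\\
(u,\partial_tu)|_{t=0}=(f,g)\in\cH^s:=H^s(\T^d)\times H^{s-1}(\T^d),
\end{cases}
\end{equation}
where $\T^d=\R^d/\Z^d$, mainly for $d=3$. We write
$$p=2\sigma+1,\qquad F(u)=|u|^{2\sigma}u,\qquad \Box=\partial_t^2-\Delta,\qquad u[t]=(u(t),\partial_tu(t)),$$
and we measure paths in
$$X^s_T:=C([0,T];H^s)\cap C^1([0,T];H^{s-1}),\qquad \|u\|_{X^s_T}:=\sup_{0\leq t\leq T}\|u[t]\|_{\cH^s}.$$
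By a \emph{regular solution} we mean a continuous solution of \eqref{nlw} with $C^\infty$ data. It is determined by its data. It is of class $C^2$ if $\sigma>\frac12$, and $C^\infty$ if $\sigma$ is an integer. For $d=3$ and $\sigma\leq2$, regular solutions are global (see \cite{Gr}). The scaling exponent in dimension three is $s_c=\frac32-\frac1\sigma$. Below it, the $H^s$ norm of regular solutions can inflate in arbitrarily short time \cite{CCT,Le01,Le05}. A second obstruction to well-posedness comes from concentration along light rays \cite{Li,LS}.

For data below $s_c$, the natural way to look for a solution is to regularize. Fix $\rho\in C_c^\infty(\R^d)$ with $\int\rho=1$, set $\rho_\epsilon=\epsilon^{-d}\rho(\cdot/\epsilon)$, and let $u^\epsilon$ be the regular solution with data $\rho_\epsilon*(f,g)$. The behaviour of $u^\epsilon$ depends on the sense in which $(f,g)$ is typical. In the following statement, for a standard bump function $\rho$, part (1) comes from the works of Burq--Tzvetkov, Oh--Pocovnicu and Sun--Xia \cite{BT14,OP,SX}, in the formulation of \cite{ST}. Part (2) is due to Sun and Tzvetkov \cite{ST}.

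\begin{thm}\label{thm:known}
Let $d=3$, $1\leq\sigma\leq2$ and $1-\frac1\sigma<s<s_c$.
\begin{enumerate}
\item There is a probability measure $\mu$ with full support in $\cH^s$, giving no mass to $\cH^{s'}$ for $s'>s$, with the following property. For $\mu$-almost every $(f,g)$ and every $T$, $u^\epsilon$ converges in $X^s_T$ to a distributional solution of \eqref{nlw}.
\item If moreover $s>\frac32-\frac2{2\sigma-1}$, then $\limsup_{\epsilon\to0}\|u^\epsilon\|_{L^\infty([0,1];H^s)}=\infty$ for all $(f,g)$ in a dense $G_\delta$ subset of $\cH^s$.
\end{enumerate}
\end{thm}

Analogues of (2) for the Schr\"odinger equation are proved in \cite{CG,CaG}. See also \cite{RT} for a numerical study, and \cite{OT} for the notion of probabilistic ill-posedness.

The growth in (2) is carried by small bubbles which tend to zero weakly. It therefore leaves two basic questions open. The first is whether $u^\epsilon$ still converges in a weaker topology, in which case the pathology would only reflect the choice of the norm. The second is whether generic data have a solution in $\cH^s$ at all, possibly obtained by another procedure. We answer both questions negatively, each in a range of exponents. The first answer follows from a stronger fact: at low regularity, the equation puts no constraint whatsoever on the strong limits of its regular solutions. Set
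$$s_0:=\frac12-\frac1{4\sigma}=\frac{p-2}{2(p-1)}.$$

\begin{thm}\label{thm:main}
Let $d=3$ and $\sigma>\frac12$, or $d=2$ and $\sigma\geq1$. Let $0\leq s<s_0$ and $T>0$. Then the regular solutions of \eqref{nlw} on $[0,T]$ are dense in $X^s_T$.
\end{thm}

\begin{rem}\label{rem:sharp}
For the cubic equation, $s_0=\frac14$. On $\T^2$ this exponent is optimal. Indeed, for $s>\frac14$ the equation is locally well-posed in $\cH^s$ by \cite{LS} and finite propagation speed. Small data then give small solutions on a fixed time interval, so the path $v(t,x)=t^2$ cannot be approximated.
\end{rem}

Thus every $(f,g)\in\cH^s$, including the good data of Theorem \ref{thm:known}, has smooth approximations whose solutions converge strongly to any prescribed path issued from $(f,g)$. For generic data, the convolution alone produces all these limits.

\begin{cor}\label{cor:generic}
Let $d,\sigma,s$ be as in Theorem \ref{thm:main}. There is a dense $G_\delta$ set $\mathcal U\subset\cH^s$ with the following property. For every $(f,g)\in\mathcal U$, every $T>0$ and every $v\in X^s_T$ with $v[0]=(f,g)$, there is a sequence $\epsilon_k\to0$ such that $u^{\epsilon_k}$ exists on $[0,T]$ and
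$$\lim_{k\to\infty}\|u^{\epsilon_k}-v\|_{X^s_T}=0.$$
Moreover, every real distribution on $(0,T)\times\T^d$ is the limit in $\mathcal D'$ of $u^\epsilon$ along some sequence $\epsilon\to0$.
\end{cor}

For the cubic equation on $\T^3$ and $0<s<\frac14$, the family $u^\epsilon$ therefore has exactly one limit point for almost all data, and every conceivable limit point for generic data. For $d=3$ and $\frac12<\sigma\leq\frac34$ we have $s_c\leq s_0$, so the corollary covers the whole range $0\leq s<s_c$.

Our answer to the second question concerns the upper part of the super-critical range, where $H^s\subset L^p$. There the equation makes sense for every $u\in L^\infty((0,T);H^s)$. We call such a $u$ a \emph{weak solution} if
\begin{equation}\label{weak}
\iint\big(u\,\Box\psi+F(u)\psi\big)\,dx\,dt=\langle g,\psi(0)\rangle-\langle f,\partial_t\psi(0)\rangle\qquad\text{for all }\psi\in C_c^\infty([0,T)\times\T^3).
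\end{equation}

\begin{thm}\label{thm:non}
Let $d=3$, $\sigma>1$ and $\frac32-\frac3{2\sigma+1}<s<s_c$. For all $(f,g)$ in a dense $G_\delta$ subset of $\cH^s$, there is no $T>0$ for which \eqref{nlw} has a weak solution in $L^\infty((0,T);H^s)$.
\end{thm}

For instance, for the quintic equation and $\frac9{10}<s<1$, almost all data have a global solution continuous in $\cH^s$, while generic data have no solution in $L^\infty_tH^s$, even locally in time. The closest earlier statements that we know of apply to restricted classes of solutions. These are solutions assumed to obey finite propagation speed in \cite[Appendix A]{BT08}, finite energy solutions with $\sigma>2$ in \cite{Le05}, and the approximations $u^\epsilon$ in \cite{ST}. Theorem \ref{thm:non} assumes nothing beyond \eqref{weak}. Its proof combines the ODE profile used in these works with a compactness argument.

We are not aware of an earlier density statement like Theorem \ref{thm:main}. It was known that smooth approximations of arbitrary data can lead to norm inflation \cite{Tz,Xia}. Non-uniqueness of weak solutions is studied in \cite{Ch} for Schr\"odinger equations and in \cite{QZ} for semilinear wave equations. In contrast with those works, our approximating functions are classical solutions.

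The proof of Theorem \ref{thm:main} rests on a mechanism different from the ODE dynamics. Any smooth function solves \eqref{nlw} up to an external force, and we hide this force in the initial data. A pulse of height $A$ and thickness $\ell$ travels at speed one, almost unchanged for a time of order one, provided $A^{p-1}\ell\ll1$. A periodic array $w$ of such pulses, filling a volume $A^{-p}$, exerts an average force $F(w)$ of order one. Yet $\|w\|_{H^s}^2\lesssim A^{2-p}\ell^{-2s}$, which can be made small exactly when $s<s_0$. The difficulty is that each pulse leaves behind it a wake of large amplitude. We control the wakes pointwise, using the positivity of the fundamental solution in the manner of John \cite{Jo}. Thin pulses moving along characteristics appear in the ill-posedness results of \cite{Li,LS,CCT}. The idea of cancelling an error with a periodic array of concentrated profiles is borrowed from convex integration \cite{DS,BV}, although no iteration takes place here.

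Our results leave a gap on $\T^3$. We do not know whether $s_0$ is optimal in that case. In particular, for the cubic equation and $\frac14\leq s<\frac12$, it remains open whether $u^\epsilon$ converges as a distribution for generic data.

\section{Travelling profiles}

In this section and the next, $d,\sigma,s,T$ are as in Theorem \ref{thm:main}. We put $\kappa=\frac{d-1}2$, so that
\begin{equation}\label{hyp}
p>2,\qquad \kappa(p-1)\geq1.
\end{equation}
Since $s<s_0$, we can fix $\theta$ with
\begin{equation}\label{theta}
\frac1{p-1}<\theta<1-2s.
\end{equation}
Let $S(t)$ be the free propagator, and let $KH$ be the solution of $\Box u=H$ with zero data. Viewing functions on $\T^2$ as functions on $\T^3$ independent of $x_3$, we have in both dimensions
\begin{equation}\label{kirchhoff}
KH(t,x)=\frac1{4\pi}\int_{z\in\R^3,\,|z|\leq t}H(t-|z|,x+z)\,\frac{dz}{|z|}.
\end{equation}
In particular $K$ preserves positivity. We shall also use the elementary bounds
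\begin{equation}\label{elementary}
K(e^{\gamma t})\leq\gamma^{-2}e^{\gamma t},\qquad \|KH\|_{X^1_T}\lesssim\|H\|_{L^2_{t,x}},\qquad \|K^2H\|_{L^\infty_{t,x}}\lesssim\|H\|_{L^1_{t,x}}.
\end{equation}
The last one holds because the forward fundamental solution of $\Box^2$ in $\R^{1+3}$ is $\frac1{8\pi}\mathbf 1_{|x|<t}$.

\subsection{Explicit estimates for arrays of plates}
All our parameters depend on a large amplitude $A$:
\begin{equation}\label{parameters}
\eta=(\log A)^{-4},\quad \ell=\eta A^{1-p},\quad b=\eta^{-\frac12}A^{1-p},\quad m=A^p\ell b^\kappa=\eta Ab^\kappa,\quad h=\lceil m^{-\frac1d}\rceil^{-1}.
\end{equation}
A pulse will have thickness $\ell$ and width $\sqrt b$, and the integral of its $p$-th power will be comparable to $m$. The pulses will be centred on the lattice $\Gamma=h\Z^d$, which contains $\Z^d$. Implicit constants never depend on $A$, and $o(1)$ refers to $A\to\infty$.

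We have $m=\eta^{1/2}A^{2-p}$ if $d=3$, and $m\leq\eta^{3/4}$ if $d=2$. Hence
\begin{equation}\label{relations}
h^d/m\to1,\qquad h\log A\to0,\qquad \ell\leq b\leq m^{1/\kappa},\qquad m^{1/(2\kappa)}=m^{1/(d-1)}=o(h).
\end{equation}

Fix a unit vector $\omega\in\R^d$. Write $x=x_\parallel\omega+x_\perp$ with $x_\perp\cdot\omega=0$, and set
$$\varrho(x)=|x_\parallel|+|x_\perp|^2,\qquad\text{so that}\qquad\varrho(x+y)\leq2\varrho(x)+2\varrho(y).$$
An \emph{array} in the direction $\omega$ is a function
$$\Pi_{\alpha,\beta}(x)=\frac m{\alpha\beta^\kappa}\sum_{k\in\Gamma}\mathbf 1\big\{|(x-k)_\parallel|\leq\alpha,\ |(x-k)_\perp|^2\leq\beta\big\},\qquad 0<\alpha\leq\beta,\quad b\leq\beta\leq m^{1/\kappa}.$$
Each plate carries a mass comparable to $m$, so $\|\Pi_{\alpha,\beta}\|_{L^1(\T^d)}\lesssim1$. The wakes will be majorized by
$$W_\omega(x)=\sum_{k\in\Gamma}\frac m{(b+\varrho(x-k))^\kappa}\,\mathbf 1\big\{b+\varrho(x-k)\leq m^{1/\kappa}\big\}.$$
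By \eqref{relations}, the $k$-th term of either sum is supported in a ball of radius $o(h)$ centred at $k$. In particular the terms have disjoint supports, and at each point either $W_\omega=0$ or $1\leq W_\omega\leq\eta A$. Finally, with $R=2T$, define
$$I^\pm\Pi(x)=\int_{z\in\R^3,\,|z|\leq R}\Pi(x+z\pm|z|\omega)\,\frac{dz}{|z|}.$$

\begin{lem}\label{lem:array}
For $A$ large, the following hold.
\begin{enumerate}
\item $I^\pm\Pi\lesssim1+W_\omega$, uniformly over all arrays $\Pi$ in the direction $\omega$.
\item $W_\omega^p\leq\sum_\beta\varepsilon_\beta\Pi_{\beta,\beta}$ for a finite family of arrays, with $\varepsilon_\beta\geq0$ and $\sum_\beta\varepsilon_\beta\lesssim(\log A)^{-1}$.
\item $\int_0^\delta W_\omega(x+t\omega)\,dt\lesssim\delta+\delta^{1-\theta}$ for all $x$ and all $\delta>0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Neither $\Pi$ nor $W_\omega$ changes when $\omega$ is replaced by $-\omega$, so it suffices to treat $I^+$. The map $z\mapsto\zeta=z+|z|\omega$ is injective off a half-line. It satisfies $|\zeta|^2=2|z|\zeta_\parallel$ and has Jacobian $\zeta_\parallel/|z|$. Thus
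$$I^+\Pi(x)=\int_{\zeta\in\R^3,\,|\zeta|^2\leq2R\zeta_\parallel}\Pi(x+\zeta)\,\frac{d\zeta}{\zeta_\parallel}.$$
If $d=2$, the variable $\zeta_3$ runs over an interval of length $O(\zeta_\parallel^{1/2})$, and we integrate it out. In both dimensions we get
$$I^+\Pi(x)\lesssim\int_{\mathcal P}\Pi(x+\zeta)\,\zeta_\parallel^{-\kappa}\,d\zeta,\qquad \mathcal P=\{\zeta\in\R^d:|\zeta|^2\leq2R\zeta_\parallel\}.$$
On $\mathcal P$ we have $\varrho(\zeta)\lesssim\zeta_\parallel\leq2R$.

Let $\Pi=\Pi_{\alpha,\beta}$. The plate centred at $k$ contributes only if $\varrho(x-k)\lesssim1$. We claim that its contribution is
\begin{equation}\label{oneplate}
O\big(m(\beta+\varrho(x-k))^{-\kappa}\big).
\end{equation}
Suppose first that $\varrho(x-k)\geq8\beta$. If $x+\zeta$ lies in the plate, then $\varrho(x+\zeta-k)\leq2\beta$, so $\varrho(\zeta)\geq\frac14\varrho(x-k)$. Hence $\zeta_\parallel\gtrsim\varrho(x-k)$, and \eqref{oneplate} follows since the plate has mass $O(m)$. Suppose next that $\varrho(x-k)<8\beta$. We integrate first in $\zeta_\perp$, over a set of measure $O(\zeta_\parallel^\kappa)$, and then in $\zeta_\parallel$, over an interval of length $2\alpha$. This gives $O(m\beta^{-\kappa})$, and the claim is proved.

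We now sum \eqref{oneplate} over $k$, using $\beta\geq b$. The terms with $b+\varrho(x-k)\leq m^{1/\kappa}$ add up to $O(W_\omega(x))$. We group the others according to $\tau/2<b+\varrho(x-k)\leq\tau$, where $\tau=2^nm^{1/\kappa}\lesssim1$ and $n\geq1$. There are $O(\log A)$ groups. The number of $k\in\Gamma$ with $\varrho(x-k)\leq\tau$ is $O\big((1+\tau/h)(1+\tau^\kappa/h^{d-1})\big)$. Since $m\sim h^d$, a group contributes
$$\lesssim m\tau^{-\kappa}+\frac{m\tau^{1-\kappa}}h+\frac m{h^{d-1}}+\frac{m\tau}{h^d}\lesssim2^{-n\kappa}+h+\tau.$$
The sum over $n$ is $O(1+h\log A)=O(1)$.

(2) Let $\beta$ run over the $O(\log A)$ numbers $2^{-n}m^{1/\kappa}\geq b$, $n\geq0$. Where $\beta/2<b+\varrho(x-k)\leq\beta$, we have $W_\omega^p\lesssim m^p\beta^{-\kappa p}$ and $\Pi_{\beta,\beta}=m\beta^{-1-\kappa}$. So we may take $\varepsilon_\beta=Cm^{p-1}\beta^{1-\kappa(p-1)}$. By \eqref{hyp} and \eqref{parameters},
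$$\varepsilon_\beta\lesssim(mb^{-\kappa})^{p-1}b=(\eta A)^{p-1}b=\eta^{p-\frac32}\leq(\log A)^{-2}.$$

(3) On the support of the $k$-th term we have
\begin{equation}\label{Wtheta}
W_\omega(x)\leq\varrho(x-k)^{-\theta}\leq|(x-k)_\parallel|^{-\theta}.
\end{equation}
If $\theta>\kappa$, this holds because $m\leq1$ and $\varrho(x-k)\leq1$. If $\theta\leq\kappa$, it holds because $mb^{\theta-\kappa}=\eta Ab^\theta\leq1$ for large $A$, as $(p-1)\theta>1$.

A segment of length at most $h$ meets the supports of $O(1)$ terms. Thus \eqref{Wtheta} gives (3) for $\delta\leq h$. Moreover, the integral over a segment of length $h$ in the direction $\omega$ is
$$\lesssim m\int_0^1(b+a)^{-\kappa}\,da\lesssim h^d\log A\lesssim h.$$
This gives (3) for $\delta\geq h$.
\end{proof}

Let $P_\lambda$, $\lambda=1,2,4,\dots$, be a Littlewood--Paley decomposition with smooth radial symbols. The next lemma is where the condition $s<s_0$ enters the estimate of the wakes.

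\begin{lem}\label{lem:source}
Let $\Pi$ be an array in the direction $\omega$, and suppose that $|H(t,x)|\leq\Pi(x-t\omega)$ on $[0,T]\times\T^d$. Then, with $c=\frac12(1-2s-\theta)>0$,
$$K|H|(t,x)\lesssim1+W_\omega(x-t\omega),\qquad\|P_\lambda KH\|_{X^s_T}\lesssim\lambda^{-c}.$$
\end{lem}

\begin{proof}
By \eqref{kirchhoff}, $K|H|(t,x)\leq I^+\Pi(x-t\omega)$. The first bound then follows from Lemma \ref{lem:array}(1).

For $\lambda=1$, the second bound follows from $\|H\|_{L^1_{t,x}}\lesssim1$. Let $\lambda\geq2$. We work on $\T^3$ and set $|D|=\sqrt{-\Delta}$. By Duhamel's formula it suffices to prove, for $0\leq t\leq T$, that
\begin{equation}\label{TT}
\Big\|\int_0^te^{\pm i\tau|D|}P_\lambda H(\tau)\,d\tau\Big\|_{L^2}^2\lesssim\lambda^{1+\theta},
\end{equation}
since $\lambda^{s-1}\lambda^{(1+\theta)/2}=\lambda^{-c}$. If $\chi(|\xi|/\lambda)$ is the symbol of $P_\lambda$, the kernel of $e^{it|D|}P_\lambda^2$ on $\R^3$ is
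$$k_\lambda(t,z)=\frac1{2\pi^2|z|}\int_0^\infty e^{it\xi}\chi(\xi/\lambda)^2\sin(\xi|z|)\,\xi\,d\xi.$$
Integrating by parts, we obtain
$$|k_\lambda(t,z)|\lesssim\frac{\lambda^2}{|z|}\sum_\pm\big\langle\lambda(t\pm|z|)\big\rangle^{-10}.$$
Expand the square in \eqref{TT} and use $\|H\|_{L^1_{t,x}}\lesssim1$. It remains to bound by $C\lambda^{1+\theta}$, uniformly in $(\tau,x)\in[0,T]\times\T^3$, the integrals
$$\int_0^T\!\!\int_{\R^3}\frac{\lambda^2}{|z|}\big\langle\lambda(\tau'-\tau\pm|z|)\big\rangle^{-10}\,\Pi(x+z-\tau'\omega)\,dz\,d\tau'.$$

The region $|z|>2T$ contributes $O(1)$, because there $|\tau'-\tau\pm|z||\geq|z|/2$, and $\Pi$ is periodic with bounded $L^1$ norm. In the region $|z|\leq2T$ we substitute $\tau'=\tau+\vartheta\mp|z|$. This region contributes at most
$$\lambda^2\int_\R\langle\lambda\vartheta\rangle^{-10}\,I^\pm\Pi\big(x-(\tau+\vartheta)\omega\big)\,d\vartheta\lesssim\lambda^2\big(\lambda^{-1}+\lambda^{\theta-1}\big)\lesssim\lambda^{1+\theta}.$$
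Here we used Lemma \ref{lem:array}(1), and then Lemma \ref{lem:array}(3) on consecutive intervals of length $1/\lambda$.
\end{proof}

\subsection{Perturbative analysis}
We call a \emph{travelling force} a finite sum
\begin{equation}\label{force}
G(t,x)=\sum_{j=1}^JG_j(x-t\omega_j),
\end{equation}
where the $G_j\in C(\T^d)$ are real and the $\omega_j$ are distinct unit vectors. The next proposition says that such a force can be replaced by a small change of the data.

\begin{prop}\label{prop:key}
Let $G$ be a travelling force, and let $v$ be a continuous solution on $[0,T]$ of $\Box v+F(v)+G=0$ with $C^\infty$ data. Then $v$ is a limit in $X^s_T$ of regular solutions of \eqref{nlw}.
\end{prop}

\begin{proof}
In this proof the constants may depend on $v$, the $G_j$ and the $\omega_j$. Put
$$W(t,x)=\sum_{j=1}^JW_{\omega_j}(x-t\omega_j).$$
At each point, either $W=0$ or $1\leq W\leq J\eta A$. For a function $H$ on $[0,T]\times\T^d$, let $[H]$ be the infimum of $\sum_i\varepsilon_i$ over all finite majorizations
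$$|H(t,x)|\leq\sum_i\varepsilon_i\,\Pi_i(x-t\omega_{j_i}),$$
where $\varepsilon_i\geq0$ and $\Pi_i$ is an array in the direction $\omega_{j_i}$. Splitting $H$ accordingly and applying Lemma \ref{lem:source}, we get
\begin{equation}\label{bracket}
K|H|\lesssim[H]\,(1+W),\qquad\|P_\lambda KH\|_{X^s_T}\lesssim[H]\,\lambda^{-c}.
\end{equation}
By Lemma \ref{lem:array}(2),
\begin{equation}\label{wake}
W\leq W^p,\qquad[W^p]=o(1).
\end{equation}

\emph{Step 1: the pulses.} Take $\phi\geq0$ smooth, supported in $\{(a,y)\in\R\times\R^{d-1}:|a|<1,\ |y|<1\}$, radial in $y$, and with $\int\phi^p=1$. With $X=x-t\omega_j$, and with $\parallel$ and $\perp$ relative to $\omega_j$, set
$$w_j(t,x)=A\sum_{k\in\Gamma}F^{-1}\big(G_j(k)\big)\,\phi\Big(\frac{(X-k)_\parallel}\ell,\frac{(X-k)_\perp}{\sqrt b}\Big),\qquad w=\sum_{j=1}^Jw_j.$$
These functions are smooth and periodic. The function $w_j$ is supported in the set $B_j$ defined by $A^p\mathbf 1_{B_j}(t,x)=\Pi_{\ell,b}(x-t\omega_j)$, the array being taken in the direction $\omega_j$. Let $B=\bigcup_jB_j$. Then $[A^p\mathbf 1_B]\leq J$, and each time slice of $B$ has measure $O(A^{-p})$.

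We have $|w|\lesssim A$ and $|\nabla_{t,x}w|\lesssim A/\ell$, and $\partial_tw_j=-\omega_j\cdot\nabla w_j$. By interpolation,
\begin{equation}\label{wsmall}
\|w\|_{X^s_T}^2\lesssim A^{2-p}\ell^{-2s}=\eta^{-2s}A^{2-p+2s(p-1)}=o(1).
\end{equation}
Since $\Box w_j=-\Delta_\perp w_j$, we also have
\begin{equation}\label{boxw}
|\Box w|\lesssim\frac Ab\,\mathbf 1_B=\eta^{\frac12}A^p\mathbf 1_B.
\end{equation}

We claim that
\begin{equation}\label{weaklimit}
\text{each spatial Fourier coefficient of }F(w)+\Box w-G\text{ tends to $0$ in }L^1(0,T).
\end{equation}
By \eqref{boxw}, $\Box w\to0$ in $L^1_{t,x}$. The $k$-th pulse contributes $mG_j(k)$ to the integral of $F(w_j)$, and $m/h^d\to1$. By convergence of Riemann sums, the Fourier coefficients of $F(w_j)$ converge to those of $G_j(x-t\omega_j)$, uniformly in $t$.

It remains to consider $F(w)-\sum_jF(w_j)$. This function is $O(A^p)$ and is supported in the sets $B_i\cap B_j$ with $i\neq j$. During $[0,T]$, a point moving with velocity $\omega_i$ meets $O(1/h)$ plates of $B_j$. It stays in each of them for a time at most $2\ell/(1-\omega_i\cdot\omega_j)$. Hence the space-time measure of $B_i\cap B_j$ is $O(A^{-p}\ell/h)=o(A^{-p})$. This proves \eqref{weaklimit}.

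\emph{Step 2: the first correction.} We look for the solution with data $v[0]+w[0]$ in the form $u=v+w+r$. The equation for $r$ is
\begin{equation}\label{eqr}
r=r_0-K\mathcal R(r),
\end{equation}
where
$$r_0=K\big(G-F(w)-\Box w\big),\qquad\mathcal R(r)=F(v+w+r)-F(v)-F(w).$$
We have $[F(w)+\Box w]\lesssim1$, and $G$ is bounded. By \eqref{bracket} and \eqref{elementary},
$$|r_0|\leq C_0(1+W),\qquad\|P_\lambda r_0\|_{X^s_T}\lesssim\lambda^{-c}+\lambda^{s-1},$$
with $C_0$ independent of $A$. For fixed $\lambda$, \eqref{weaklimit} shows that $P_\lambda r_0\to0$ in $X^s_T$. Therefore
\begin{equation}\label{r0small}
\|r_0\|_{X^s_T}=o(1).
\end{equation}
Set $\psi_0=\min(|r_0|,C_0)$. Then
$$|r_0|\leq\psi_0+C_0W,\qquad0\leq\psi_0\leq C_0,\qquad\|\psi_0\|_{L^2_{t,x}}=o(1).$$

\emph{Step 3: a pointwise majorant.} Outside $B$ we have $w=0$, so that $|\mathcal R(r)|\leq C_*(|r|+|r|^p)$, where $C_*$ depends only on $p$ and $\|v\|_{L^\infty}$. Define successively
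$$C_1=4^pC_*(1+C_0^{p-1}),\qquad\psi_1=C_1K\psi_0,\qquad C_2=4^pC_*\big(1+(1+C_1C_0T^2)^{p-1}\big),\qquad\gamma=\sqrt{2C_2}.$$
Then $0\leq\psi_1\leq C_1C_0T^2$, and \eqref{elementary} gives
\begin{equation}\label{psi1}
\|\psi_1\|_{L^2_{t,x}}=o(1),\qquad\|K\psi_1\|_{L^\infty_{t,x}}=o(1).
\end{equation}
Fix $0<\varepsilon\leq e^{-\gamma T}$, and put
$$\Xi=\psi_0+\psi_1+\varepsilon e^{\gamma t}+(C_0+1)W.$$

Suppose that $|r|\leq\Xi$. On $B$ we have $|v|+|r|\lesssim\eta A$ and $|w|\lesssim A$, hence $|\mathcal R(r)|\lesssim\eta A^p$. Outside $B$ we bound $|r|+|r|^p$ by treating the four terms of $\Xi$ separately, and we use $W\leq W^p$. Altogether,
\begin{equation}\label{Rbound}
|\mathcal R(r)|\leq C_1\psi_0+C_2\big(\psi_1+\varepsilon e^{\gamma t}\big)+\mathcal E,\qquad\mathcal E:=C\big(\eta A^p\mathbf 1_B+W^p\big).
\end{equation}
By \eqref{wake}, $[\mathcal E]=o(1)$. We apply $K$ to \eqref{Rbound} and use \eqref{elementary}, \eqref{bracket} and \eqref{psi1}. For $A$ large depending on $\varepsilon$, we obtain
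$$|r_0-K\mathcal R(r)|\leq\psi_0+C_0W+\psi_1+\tfrac12\varepsilon e^{\gamma t}+o(1)(1+W)\leq\Xi.$$

Thus the map $r\mapsto r_0-K\mathcal R(r)$ preserves the closed set of continuous functions with $|r|\leq\Xi$. For fixed $A$, the function $\mathcal R$ is pointwise Lipschitz on this set. By \eqref{elementary}, the map is then a contraction for the norm $\sup e^{-\gamma't}|r|$ when $\gamma'$ is large enough, depending on $A$. So \eqref{eqr} has a continuous solution with $|r|\leq\Xi$, and $u=v+w+r$ is a regular solution of \eqref{nlw} on $[0,T]$.

\emph{Step 4: convergence.} By \eqref{Rbound}, we can write $\mathcal R(r)=\mathcal R_1+\mathcal R_2$ with
$$\|\mathcal R_1\|_{L^2_{t,x}}\leq C\varepsilon+o(1),\qquad[\mathcal R_2]=o(1),$$
where $C$ does not depend on $\varepsilon$. We estimate $K\mathcal R_1$ by \eqref{elementary} and $K\mathcal R_2$ by \eqref{bracket}. Together with \eqref{wsmall} and \eqref{r0small}, this gives
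$$\limsup_{A\to\infty}\|u-v\|_{X^s_T}\leq C\varepsilon.$$
Since $\varepsilon$ can be taken arbitrarily small, Proposition \ref{prop:key} is proved.
\end{proof}

\section{Proof of the main theorem}

We first recall the stability of bounded solutions.

\begin{lem}\label{lem:stab}
Let $v$ be a continuous solution on $[0,T]$ of $\Box v+F(v)+G=0$, with $v[0]\in\cH^2$ and $G$ continuous. Let $(D_n,G^n)\to(v[0],G)$ in $\cH^2\times C([0,T]\times\T^d)$. Then, for large $n$, the equation with data $D_n$ and force $G^n$ has a continuous solution $v_n$ on $[0,T]$, and $v_n\to v$ uniformly and in $X^1_T$.
\end{lem}

\begin{proof}
The difference $r=v_n-v$ must solve
$$r=S(t)(D_n-v[0])-K(G^n-G)-K\big(F(v+r)-F(v)\big).$$
The first two terms tend to $0$ uniformly, since $H^2\subset L^\infty$. Let $L$ be the Lipschitz constant of $F$ on $\{|u|\leq\|v\|_{L^\infty}+1\}$, and let $\gamma^2=2L$. For large $n$, \eqref{elementary} shows that the right-hand side is a contraction on any fixed small ball for the norm $\sup e^{-\gamma t}|r|$. Thus $r$ exists and tends to $0$ uniformly. The energy estimate gives the convergence in $X^1_T$.
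\end{proof}

The spatial mean of a travelling force does not depend on time. This is the only obstruction to the density of such forces.

\begin{lem}\label{lem:dense}
Let $G\in C([0,T]\times\T^d)$ be real, with $\int_{\T^d}G(t,x)\,dx$ independent of $t$. Then $G$ is a uniform limit of travelling forces.
\end{lem}

\begin{proof}
Using Fej\'er means in $x$, it suffices to treat the real part of $a(t)e^{2\pi i\xi\cdot x}$, with $\xi\in\Z^d$ and $a$ continuous. If $\xi=0$, then $a$ is constant and there is nothing to prove.

Let $\xi\neq0$. Since $d\geq2$, the numbers $\xi\cdot\omega$ with $|\omega|=1$ fill an interval. A measure on $[0,T]$ which annihilates all the functions $e^{-2\pi it\,\xi\cdot\omega}$ has an entire Fourier transform vanishing on an interval, and is therefore zero. By the Hahn--Banach theorem, these functions span a dense subspace of $C([0,T])$. Hence $a(t)e^{2\pi i\xi\cdot x}$ is a uniform limit of linear combinations of the functions $e^{2\pi i\xi\cdot(x-t\omega)}$.
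\end{proof}

We remove the obstruction by adding a concentrated bump, which is possible because $H^s\not\subset L^p$.

\begin{lem}\label{lem:mean}
Every $v\in C^\infty([0,T]\times\T^d)$ is a limit in $X^s_T$ of functions $v_\delta\in C^2([0,T]\times\T^d)$ which have $C^\infty$ data, and for which $\int_{\T^d}\big(\Box v_\delta+F(v_\delta)\big)dx$ is independent of $t$.
\end{lem}

\begin{proof}
The function $M(t)=\int(\Box v+F(v))\,dx$ is $C^2$, since $p>2$. Take $M_0>\max M$ and set $\nu(t)=(M_0-M(t))^{1/p}$. Choose $\psi\in C_c^\infty(\R^d)$ with $\int\psi=0$ and $\int F(\psi)=1$. For small $\delta$, regard $\psi_\delta=\delta^{-d/p}\psi(\cdot/\delta)$ as a function on $\T^d$. Since $s<s_0\leq\frac d2-\frac dp$, we have $\|\psi_\delta\|_{H^s}\to0$ as $\delta\to0$.

Set
$$v_\delta(t,x)=v(t,x)+\nu(t)\psi_\delta(x)+\zeta(t),$$
where $\zeta(0)=\zeta'(0)=0$ and
$$\zeta''+\int_{\T^d}\big(F(v+\zeta+\nu\psi_\delta)-F(v)-F(\nu\psi_\delta)\big)\,dx=0.$$
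As long as $|\zeta|\leq1$, the integral is
$$O\Big(|\zeta|+\int_{\operatorname{supp}\psi_\delta}\big(1+|\psi_\delta|^{p-1}\big)\,dx\Big)=O\big(|\zeta|+\delta^{d/p}\big).$$
By Gronwall's inequality, $\zeta$ exists on $[0,T]$ for small $\delta$ and tends to $0$ in $C^1$. Thus $v_\delta\to v$ in $X^s_T$. Finally, $\int\Box(\nu\psi_\delta)\,dx=0$ and $\int F(\nu\psi_\delta)\,dx=\nu^p$. Therefore $\int(\Box v_\delta+F(v_\delta))\,dx=M+\nu^p=M_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal C$ be the closure in $X^s_T$ of the set of regular solutions. Smooth functions are dense in $X^s_T$. By Lemma \ref{lem:mean}, it is therefore enough to show that $v\in\mathcal C$ whenever $v$ is $C^2$, has $C^\infty$ data, and $G=-\Box v-F(v)$ has constant spatial mean.

By Lemma \ref{lem:dense}, $G$ is the uniform limit of travelling forces $G^n$. By Lemma \ref{lem:stab}, the solutions $v_n$ of $\Box v_n+F(v_n)+G^n=0$ with data $v[0]$ exist on $[0,T]$ for large $n$, and converge to $v$ in $X^s_T$. By Proposition \ref{prop:key}, each $v_n$ belongs to $\mathcal C$. Hence $v\in\mathcal C$.
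\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:generic}]
Paths can be continued by the free evolution, so we may assume that $T\in\N$. Let $\mathcal V_T$ be a countable dense subset of $X^s_T$. For $v\in X^s_T$ and $D\in\cH^s$, put
$$v_D=v+S(t)(D-v[0]),$$
and let $u^\epsilon_D$ be the regular solution with data $\rho_\epsilon*D$. For $v\in\mathcal V_T$ and $n\geq1$, define
$$\mathcal O_{T,v,n}=\Big\{D\in\cH^s:\ \text{for some }\epsilon<\tfrac1n,\ u_D^\epsilon\text{ exists on }[0,T]\text{ and }\|u^\epsilon_D-v_D\|_{X^s_T}<\tfrac1n\Big\}.$$

This set is open. Indeed, for fixed $\epsilon$ the map $D\mapsto\rho_\epsilon*D$ is continuous from $\cH^s$ to $\cH^2$, so Lemma \ref{lem:stab} applies, and $D\mapsto v_D$ is continuous.

It is also dense. Let $D_0\in\cH^s$ and $\delta>0$. Theorem \ref{thm:main} gives a regular solution $u$ with $\|u-v_{D_0}\|_{X^s_T}<\delta$. Its data $D=u[0]$ satisfy $\|D-D_0\|_{\cH^s}<\delta$, so $\|u-v_D\|_{X^s_T}\leq C_T\delta$. Since $D$ is smooth, Lemma \ref{lem:stab} shows that $u^\epsilon_D\to u$ in $X^s_T$ as $\epsilon\to0$. Hence $D\in\mathcal O_{T,v,n}$ if $C_T\delta<1/n$.

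By Baire's theorem, $\mathcal U=\bigcap_{T,v,n}\mathcal O_{T,v,n}$ is a dense $G_\delta$ set. Let $D\in\mathcal U$, and let $v\in X^s_T$ satisfy $v[0]=D$. If $v^k\in\mathcal V_T$ tends to $v$, then $v^k_D$ also tends to $v$. Since $D\in\mathcal O_{T,v^k,k}$ for every $k$, the first assertion follows.

Finally, let $\Lambda$ be a real distribution on $(0,T)\times\T^d$, and take test functions $\Lambda_k\to\Lambda$. Let $\chi\in C_c^\infty(\R)$ be equal to $1$ near $0$. The paths $v_k=\Lambda_k+\chi(kt)S(t)D$ have data $D$ and tend to $\Lambda$ in $\mathcal D'$. Choose $\epsilon_k<1/k$ with $\|u_D^{\epsilon_k}-v_k\|_{X^s_T}<1/k$. Then $u^{\epsilon_k}_D\to\Lambda$ in $\mathcal D'$.
\end{proof}

\section{Proof of the non-existence theorem}

Let $\sigma$ and $s$ be as in Theorem \ref{thm:non}, so that $0<s<\frac32$. Define $q$ and $r$ by $\frac3q=\frac32-s$ and $\frac3r=\frac32-\frac s2$. Then $q>p$ and $r>2$. The embeddings $H^s\subset L^q$ and $H^s\subset B^{s/2}_{r,\infty}$ give
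\begin{equation}\label{embed}
\|u\|_{L^q(\T^3)}+\sup_{z\neq0}|z|^{-\frac s2}\|u(\cdot+z)-u\|_{L^r(\T^3)}\lesssim\|u\|_{H^s(\T^3)}.
\end{equation}

\begin{lem}\label{lem:compact}
Let $I$ be a bounded interval, and let $(a_n)$ be a bounded sequence of real numbers. Let $U_n$ be distributional solutions of $\partial_t^2U_n-a_n\Delta U_n+F(U_n)=0$ on $I\times\R^3$. Suppose that for each ball $\Omega$,
$$\sup_n\Big(\|U_n\|_{L^\infty(I;L^q(\Omega))}+\sup_{0<|z|\leq1}|z|^{-\frac s2}\|U_n(\cdot,\cdot+z)-U_n\|_{L^\infty(I;L^r(\Omega))}\Big)<\infty.$$
Then a subsequence of $(U_n)$ converges in $L^p(I\times\Omega)$ for every ball $\Omega$.
\end{lem}

\begin{proof}
Fix a mollifier in $x$. The mollified functions are bounded on $I\times\Omega$, together with their first spatial derivatives. By the equation, their second time derivatives are bounded as well, and hence so are their first time derivatives. They therefore form a precompact family in $L^1(I\times\Omega)$. By the bound on translations, they approximate $U_n$ in $L^1(I\times\Omega)$, uniformly in $n$, as the mollifier concentrates. So $(U_n)$ is precompact in $L^1(I\times\Omega)$. We conclude by interpolation with $L^q$ and a diagonal extraction.
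\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:non}]
For $j\geq1$, let $\mathcal F_j$ be the set of data which have a weak solution on $(0,1/j)$ with $\|u\|_{L^\infty H^s}\leq j$. By \eqref{embed} and Lemma \ref{lem:compact}, we can pass to the limit in \eqref{weak}, so $\mathcal F_j$ is closed in $\cH^s$. All data having a weak solution on some time interval belong to $\bigcup_j\mathcal F_j$. By Baire's theorem, it suffices to show that each $\mathcal F_j$ has empty interior.

Suppose that $\mathcal F_j$ contains a ball centred at smooth data $(f_0,g_0)$. Take a radial $\varphi\in C_c^\infty(\R^3)$, supported in $|y|\leq1$, with $\varphi>0$ and $\nabla\varphi\neq0$ on $0<|y|<1$. For large $\lambda$, set $A=\lambda^{\frac32-s}$. Then $\|A\varphi(\lambda\cdot)\|_{H^s(\T^3)}$ is bounded in $\lambda$. After multiplying $\varphi$ by a small constant, we may assume that
$$\big(f_0+A\varphi(\lambda\cdot),\,g_0\big)\in\mathcal F_j\qquad\text{for all large }\lambda.$$
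Let $u_\lambda$ be a corresponding weak solution, viewed as a periodic function on $\R^3$, and put
$$U_\lambda(\tau,y)=A^{-1}u_\lambda(A^{-\sigma}\tau,y/\lambda),\qquad0<\tau<A^\sigma/j.$$
In the sense of \eqref{weak}, this function solves
$$\partial_\tau^2U_\lambda-(\lambda A^{-\sigma})^2\Delta U_\lambda+F(U_\lambda)=0,$$
and its data converge locally uniformly to $(\varphi,0)$ as $\lambda\to\infty$. Moreover $\lambda A^{-\sigma}\to0$, because $s<s_c$.

The left-hand side of \eqref{embed}, computed on a period cell, is invariant under this rescaling. So the hypotheses of Lemma \ref{lem:compact} hold on every bounded time interval. Along a subsequence, $U_\lambda$ converges in $L^p_{\mathrm{loc}}([0,\infty)\times\R^3)$ to a weak solution $U$ of $\partial_\tau^2U+F(U)=0$ with data $(\varphi,0)$. By Fatou's lemma, for every $z$,
\begin{equation}\label{modulus}
\|U(\tau,\cdot+z)-U(\tau,\cdot)\|_{L^r(\R^3)}\leq Cj\,|z|^{\frac s2}\qquad\text{for almost every }\tau>0.
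\end{equation}

By Fubini's theorem, $U(\cdot,y)$ is a weak solution of the ordinary differential equation for almost every $y$, and hence a classical one. Therefore
$$U(\tau,y)=\varphi(y)\,V\big(\tau\varphi(y)^\sigma\big),\qquad\text{where}\quad V''+F(V)=0,\quad V(0)=1,\quad V'(0)=0.$$
This function is continuous, bounded, and supported in $|y|\leq1$. In particular \eqref{modulus} holds for all $\tau$ and $z$. By the Kolmogorov--Riesz theorem, the family $\{U(\tau):\tau>0\}$ is precompact in $L^2(\R^3)$.

On the other hand, $V$ is periodic. It has mean zero because $F$ is odd, while $V^2$ has a positive mean $\overline{V^2}$. Since $\nabla\varphi\neq0$ on $0<|y|<1$, we can use $\varphi^\sigma$ as a radial coordinate there. The Riemann--Lebesgue lemma for periodic functions then gives, as $\tau\to\infty$,
$$U(\tau)\rightharpoonup0\quad\text{weakly in }L^2,\qquad\|U(\tau)\|_{L^2}^2\to\overline{V^2}\,\|\varphi\|_{L^2}^2>0.$$
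This contradicts the precompactness, and completes the proof of Theorem \ref{thm:non}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BV} T. Buckmaster, V. Vicol, \emph{Nonuniqueness of weak solutions to the Navier--Stokes equation}, Ann. of Math. 189 (2019), 101--144.

\bibitem{BT08} N. Burq, N. Tzvetkov, \emph{Random data Cauchy theory for supercritical wave equations I: local theory}, Invent. Math. 173 (2008), 449--475.

\bibitem{BT14} N. Burq, N. Tzvetkov, \emph{Probabilistic well-posedness for the cubic wave equation}, J. Eur. Math. Soc. 16 (2014), 1--30.

\bibitem{CG} N. Camps, L. Gassot, \emph{Pathological set of initial data for scaling-supercritical nonlinear Schr\"odinger equations}, Int. Math. Res. Not. (2023).

\bibitem{CaG} R. Carles, L. Gassot, \emph{Pathological set with loss of regularity for nonlinear Schr\"odinger equations}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire.

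\bibitem{Ch} M. Christ, \emph{Nonuniqueness of weak solutions of the nonlinear Schr\"odinger equation}, arXiv:math/0503366.

\bibitem{CCT} M. Christ, J. Colliander, T. Tao, \emph{Ill-posedness for nonlinear Schr\"odinger and wave equations}, arXiv:math/0311048.

\bibitem{DS} S. Daneri, L. Sz\'ekelyhidi Jr., \emph{Non-uniqueness and h-principle for H\"older-continuous weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. 224 (2017), 471--514.

\bibitem{Gr} M. Grillakis, \emph{Regularity and asymptotic behavior of the wave equation with a critical nonlinearity}, Ann. of Math. 132 (1990), 485--509.

\bibitem{Jo} F. John, \emph{Blow-up of solutions of nonlinear wave equations in three space dimensions}, Manuscripta Math. 28 (1979), 235--268.

\bibitem{Le01} G. Lebeau, \emph{Non linear optic and supercritical wave equation}, Bull. Soc. Roy. Sci. Li\`ege 70 (2001), 267--306.

\bibitem{Le05} G. Lebeau, \emph{Perte de r\'egularit\'e pour les \'equations d'ondes sur-critiques}, Bull. Soc. Math. France 133 (2005), 145--157.

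\bibitem{Li} H. Lindblad, \emph{A sharp counterexample to the local existence of low-regularity solutions to nonlinear wave equations}, Duke Math. J. 72 (1993), 503--539.

\bibitem{LS} H. Lindblad, C. Sogge, \emph{On existence and scattering with minimal regularity for semilinear wave equations}, J. Funct. Anal. 130 (1995), 357--426.

\bibitem{OP} T. Oh, O. Pocovnicu, \emph{A remark on almost sure global well-posedness of the energy-critical defocusing nonlinear wave equations in the periodic setting}, Tohoku Math. J. 69 (2017), 455--481.

\bibitem{OT} T. Oh, N. Tzvetkov, \emph{On probabilistic ill-posedness}, arXiv:2607.07628.

\bibitem{QZ} P. Qu, M. Zhang, \emph{Sharp non-uniqueness of weak solutions to the semilinear wave equation}, arXiv:2609.15442.

\bibitem{RT} W. Ruffenach, N. Tzvetkov, \emph{Numerical study of probabilistic well-posedness of one dimensional fractional nonlinear wave equations}, arXiv:2604.05938.

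\bibitem{ST} C. Sun, N. Tzvetkov, \emph{Concerning the pathological set in the context of probabilistic well-posedness}, C. R. Math. Acad. Sci. Paris 358 (2020), 989--999.

\bibitem{SX} C. Sun, B. Xia, \emph{Probabilistic well-posedness for supercritical wave equations with periodic boundary condition on dimension three}, Illinois J. Math. 60 (2016), 481--503.

\bibitem{Tz} N. Tzvetkov, \emph{Random data wave equations}, in: Singular random dynamics, Lecture Notes in Math. 2253, Springer, 2019.

\bibitem{Xia} B. Xia, \emph{Generic ill-posedness for wave equation of power type on three-dimensional torus}, Int. Math. Res. Not. (2021).

\end{thebibliography}

\end{document}
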